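\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathsf H}
\newcommand{\CD}{\mathbf C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\bfeta}{\boldsymbol\eta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Small energy stabilization for the 1D cubic Klein--Gordon equation without a Fermi Golden Rule hypothesis}
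\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all small finite energy solutions of the cubic Klein--Gordon equation on the line decay locally to zero, for \emph{every} bounded compactly supported potential with no threshold resonance and with a single internal mode, of frequency above one third of the mass. The Fermi Golden Rule is not assumed: we show that it cannot fail at all orders. The proof continues a hypothetical family of breathers into the continuous spectrum. There the family meets an obstruction which is independent of the potential, and which we detect by reduction modulo primes.
\end{abstract}

\section{Introduction}

Fix $m>0$, $\sigma\in\{1,-1\}$ and a compactly supported $V\in L^\infty(\R,\R)$. We study the real valued solutions of
\begin{equation}\label{NLKG}
\partial_t^2u+Lu+\sigma u^3=0,\qquad L=-\partial_x^2+V+m^2,\qquad (t,x)\in\R\times\R .
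\end{equation}
We write $\mathbf u=(u,\partial_tu)$ and $\mathcal H(J)=H^1(J)\times L^2(J)$, with $\mathcal H=\mathcal H(\R)$. The operator $L$ will have a single eigenvalue $\lambda^2>0$, with eigenfunction $\phi$. The conserved energy is then coercive near $0$. So, if $\delta:=\|\mathbf u(0)\|_{\mathcal H}$ is small, the solution is global and $\sup_t\|\mathbf u(t)\|_{\mathcal H}\lesssim\delta$.

The linearized equation has the localized periodic solution $\cos(\lambda t)\phi(x)$. The usual sufficient condition for the nonlinearity to destroy it is the Fermi Golden Rule (FGR):
\begin{equation}\label{eq:classical}
\int_\R\phi^3g\,dx\neq0\quad\text{for some bounded solution $g$ of }Lg=9\lambda^2g .
\end{equation}
Our main result requires neither \eqref{eq:classical} nor any substitute for it. Its hypotheses concern only the spectrum of $L$. In the statement, $\bPhi[z]=(\Re z,-\lambda\Im z)\phi+O(|z|^3)$ is the refined profile constructed in Sect.~\ref{sec:profile}.

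\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass:mode} and \ref{ass:res} below, there exist an odd integer $M\ge3$ and $\delta_0>0$ such that every solution of \eqref{NLKG} with $\delta<\delta_0$ can be written as
\[
\mathbf u(t)=\bPhi[z(t)]+\bfeta(t),\qquad z\in C^1(\R,\C),\quad \bfeta\in C^0(\R,\mathcal H),
\]
where, for every bounded interval $J$,
\begin{gather}
\int_\R\big(|z(t)|^{2M}+\|\bfeta(t)\|_{\mathcal H(J)}^2\big)\,dt\le C_J\,\delta^2,\label{eq:main1}\\
\lim_{t\to\pm\infty}\big(|z(t)|+\|\mathbf u(t)\|_{\mathcal H(J)}\big)=0 .\label{eq:main2}
\end{gather}
In particular, \eqref{NLKG} has no nonzero small periodic or almost periodic solution.
\end{theorem}

In Sect.~\ref{sec:profile} we define an analytic function $\Gamma(\mu)$ which measures the radiation of the internal mode, $\mu$ being $\sigma$ times the square of the amplitude. Condition \eqref{eq:classical} says that $\Gamma'(0)\ne0$. When it fails, the higher Taylor coefficients of $\Gamma$ give the FGR conditions of higher order. The core of the paper is that these never all fail.

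\begin{theorem}\label{thm:FGR}
Under Assumptions \ref{ass:mode} and \ref{ass:res}, the function $\Gamma$ does not vanish identically.
\end{theorem}

The nonlinear FGR was introduced by Sigal \cite{Sigal}. Assuming the three dimensional form of \eqref{eq:classical}, Soffer and Weinstein \cite{SW} proved the decay of small solutions of the cubic equation with one eigenvalue and $3\lambda>m$. General spectral configurations were treated by Bambusi and Cuccagna \cite{BC} and by Lei, Liu and Yang \cite{LLY}. In dimension 1, following Kowalczyk, Martel and Mu\~noz \cite{KMM1,KMM2} and Kowalczyk and Martel \cite{KM}, local decay in the energy space was proved by Cuccagna, Maeda and Scrobogna \cite{CMS}. That paper, which is our starting point, assumes an FGR and the repulsivity of a Darboux transform of $V$. Recent results include global asymptotics for a quartic equation \cite{CDKP} and the asymptotic stability of moving kinks with an internal mode \cite{CLY}.

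In all these works the FGR is assumed, or shown to be generic, or verified for a particular model. It does fail for some potentials, even for square wells, see Remark \ref{rem:well}. One may then pass to the next order, as discussed for NLS by Gang and Sigal \cite{GS}, but this replaces one nonvanishing condition by another. Genericity arguments leave open whether an exceptional potential could cancel the radiation at every order, and so support an undamped internal mode. Theorems \ref{thm:main} and \ref{thm:FGR} exclude this in the one dimensional version of the setting of \cite{SW}. To our knowledge, radiation damping for \eqref{NLKG} had not been proved under linear spectral hypotheses alone.

Theorem \ref{thm:FGR} is proved by contradiction, in three steps.
\begin{enumerate}
\item If $\Gamma\equiv0$, a curve of exact breathers of the defocusing equation bifurcates from $0$. We follow it to finite amplitude and show that its frequency $\omega$ reaches the threshold $m$.
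\item Outside the support of $V$, these breathers are sums of a universal series of exponentials, so they are periodic in an imaginary direction of $x$. We continue them analytically in $\omega$ around the threshold, as outgoing complex solutions, to real frequencies $\omega>m$. The periodicity survives, and hence so does the series.
\item The series does not exist when $\omega^2=m^2\big(1+\frac2{p(p-3)}\big)$ and $p$ is a prime with $p\equiv1\pmod 6$. These frequencies accumulate at $m$.
\end{enumerate}

Several ingredients come from elsewhere. Step 1 is in the spirit of analytic global bifurcation theory \cite{BT}, and Step 2 uses a nonlinear form of exterior complex scaling \cite{Simon}. For $V=0$, series of exponentials, their poles in the frequency and the special role of the sine--Gordon equation were studied by Kichenassamy \cite{Ki}; see also \cite{BMW,De1,GGSZ} for nonexistence of breathers without a potential. The residues at those poles are tree amplitudes for particle production, see \cite{Dorey}. Here we need resonances of arbitrarily high order, since only these approach the threshold. Number theoretic arguments appear in a different breather problem in Denzler \cite{De2}.

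The passage from Theorem \ref{thm:FGR} to Theorem \ref{thm:main} uses known tools: a refined profile and an FGR functional as in \cite{CMS,KM}, the first virial estimate of \cite{KMM2}, and, as in Cuccagna and Maeda \cite{CM1,CM2}, Kato smoothing in place of the second virial estimate. The last of these makes repulsivity unnecessary.

We do not treat several eigenvalues, the case $3\lambda\le m$, or other nonlinearities, which \cite{CMS} covers under an FGR hypothesis. The compact support of $V$ is used in an essential way in Step 2. The proof gives no bound on $M$.

\subsection{Assumptions and refined profile}\label{sec:profile}

\begin{assumption}\label{ass:mode}
$L$ has exactly one eigenvalue $\lambda^2$, and $m/3<\lambda<m$.
\end{assumption}

\begin{assumption}\label{ass:res}
The equation $-y''+Vy=0$ has no nonzero bounded solution.
\end{assumption}

\begin{notation}
By scaling we take $m=1$. We set $\kappa=\sqrt{1-\lambda^2}$ and $\gamma=\kappa/4$, and we fix $\ell_0$ with $\operatorname{supp}V\subset[-\ell_0,\ell_0]$. A prime on a function of $x$ denotes $\partial_x$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\R,\R)$. We denote by $\HH^j$ the space of the series $h=\sum_{n\ge1\text{ odd}}h_n\cos n\theta$ with complex coefficients and $\|h\|_j^2:=\sum n^{2j}|h_n|^2<\infty$. We write $h_\perp=h-h_1\cos\theta$, $\HH^j_\perp=\{h\in\HH^j:h_1=0\}$, and
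\[
(f,h)=\sum f_nh_n=\frac1\pi\int_0^{2\pi}fh\,d\theta .
\]
The Cauchy data of a function $U(\theta,x)$ are $\CD U(x)=(U(\cdot,x),U'(\cdot,x))\in\mathcal E:=\HH^1\times\HH^0$. The Wronskian of two such functions is $\cW(U,\widetilde U)=(U',\widetilde U)-(U,\widetilde U')$.
\end{notation}

We look for periodic solutions $U(\omega t,x)$ by solving
\begin{equation}\label{eq:per}
\omega^2\partial_\theta^2U+LU+\mu U^3=0,\qquad\omega^2=1-\eps^2 .
\end{equation}
With $K=\operatorname{diag}(k_n)$ and $k_n^2=n^2\omega^2-1$, this reads $U''+K^2U=VU+\mu U^3$. For real $\omega>0$ it is a semilinear wave equation in which $x$ plays the role of time, and it is locally well posed in $\mathcal E$.

For integers $a,b\ge0$ with $a+b$ odd, set $\Delta_{ab}=(a-b)^2-1+4ab\eps^2$ and consider the recursion
\begin{equation}\label{eq:rec}
c_{10}=c_{01}=1,\qquad
\Delta_{ab}\,c_{ab}=8\sum_{\substack{a_1+a_2+a_3=a\\ b_1+b_2+b_3=b}}c_{a_1b_1}c_{a_2b_2}c_{a_3b_3}.
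\end{equation}
It is the condition for the series
\begin{equation}\label{eq:series}
\psi(\eps,\mu)=\sum_{a,b}c_{ab}\Big(\frac\mu8\Big)^{\frac{a+b-1}2}\Big(\frac{e^{\im\theta-\eps x}}2\Big)^a\Big(\frac{e^{-\im\theta-\eps x}}2\Big)^b=e^{-\eps x}\cos\theta+\cdots
\end{equation}
to solve \eqref{eq:per} with $V=0$. For $\eps$ in a small complex neighborhood of a compact subset of $(0,1]$, we have $\Re\Delta_{ab}\gtrsim1$ when $a+b\ge3$. Then \eqref{eq:rec} has a unique solution, and $|c_{ab}|\le C^{a+b}$ by comparison with the majorant equation $F=w_1+w_2+CF^3$. So \eqref{eq:series} converges for large $\Re x$.

Let $\psi^\pm(\eps,\mu)$ be the solution of \eqref{eq:per} which equals $\psi(\eps,\mu)(\theta,\pm x)$ for $\pm x\gg1$, continued as far as it exists. Note that $c\,\psi^\pm(\eps,c^2\mu)$ also solves \eqref{eq:per}, for any $c$.

\begin{lemma}\label{lem:analytic}
Let $\eps_0\in(0,1)$ and $\mu_0\in\R$, and suppose that $\psi^+(\eps_0,\mu_0)$ exists on $[x_0,\infty)$. Then so does $\psi^+(\eps,\mu)$ for $(\eps,\mu)$ in a complex neighborhood of $(\eps_0,\mu_0)$. The functions $e^{\eps x}\psi^+$ and $e^{\eps x}\partial_x\psi^+$ are bounded, and holomorphic in $(\eps,\mu,\theta)$, for $x\ge x_0$ and $\theta$ in a strip around $\R$. The symmetric statement holds for $\psi^-$.
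\end{lemma}

\begin{proof}
On some half line $[x_1,\infty)$ this follows from \eqref{eq:series}. At $(\eps_0,\mu_0)$, the translates in $\theta$ of the Cauchy data at $x_1$ depend holomorphically, in $\mathcal E$, on a small complex translation parameter. Solutions depend holomorphically on their data. Hence $\psi^+(\eps_0,\mu_0)$ is holomorphic in a strip in $\theta$, uniformly on $[x_0,x_1]$.

For small $\varrho>0$, consider the norm
\[
\sup_{x_0\le x\le x_1}\Big(\sum_n n^2e^{2n\varrho(1+x-x_0)}|U_n(x)|^2\Big)^{1/2}.
\]
If $\eps$ is close to $\eps_0$ and $x\le y$, then $\sin(k_n(y-x))/k_n=O(n^{-1}e^{n\varrho(y-x)})$. So the Duhamel equation with data at $x_1$ is holomorphic in $(\eps,\mu,U)$ for this norm. Its derivative in $U$ is the identity plus a Volterra operator, and the implicit function theorem applies.
\end{proof}

We have $\psi^\pm(\eps,0)=f_\pm(x,\eps)\cos\theta$, where $f_\pm$ are the Jost solutions of $Lf=\omega^2f$. We normalize the ground state by $\phi=f_+(\cdot,\kappa)=\tau_0f_-(\cdot,\kappa)$, so that $\tau_0>0$. Near $(\kappa,\tau_0,0)$ define the analytic map
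\[
\mathcal M(\eps,\tau,\mu)=\CD\big(\psi^+(\eps,\mu)-\tau\psi^-(\eps,\tau^2\mu)\big)(0)\in\mathcal E ,
\]
and let $\mathcal M_1\in\C^2$ be its first harmonic. Up to sign, the Jacobian of $\mathcal M_1$ in $(\eps,\tau)$ at $(\kappa,\tau_0,0)$ is the $\eps$--derivative of the Wronskian of $f_+$ and $f_-$. This Wronskian has a simple zero at $\kappa$, see \cite{DT}. So, near that point,
\begin{equation}\label{eq:IFT}
\mathcal M_1(\eps,\tau,\mu)=0\iff(\eps,\tau)=(\eps(\mu),\tau(\mu)),
\end{equation}
for analytic functions $\eps(\mu),\tau(\mu)$ which are real for real $\mu$. We set
\[
\Gamma(\mu):=\mathcal M(\eps(\mu),\tau(\mu),\mu).
\]
Thus $\Gamma(0)=0$, and $\Gamma(\mu)=0$ means that the two solutions glue to an exponentially localized periodic solution. At first order in $\mu$, their third harmonics are the solutions of $(L-9\lambda^2)y=-\phi^3/4$ which decay at $+\infty$ and at $-\infty$ respectively. Hence $\Gamma'(0)\ne0$ is equivalent to \eqref{eq:classical}.

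\begin{remark}\label{rem:well}
Take $V=-v1_{[-1,1]}$ with $0<v<\pi^2/4$, and let $m$ vary. Assumptions \ref{ass:mode} and \ref{ass:res} hold for all large $m$. Let $k^2=9\lambda^2-m^2$, and let $g$ be the even solution in \eqref{eq:classical} with $g(0)=1$. Integration by parts gives $\int\phi^3g=4v\phi(1)^3k^{-3}(\sin k+o(1))$ as $m\to\infty$. Odd solutions contribute nothing. So \eqref{eq:classical} fails for an unbounded sequence of masses.
\end{remark}

\begin{proposition}[Refined profile]\label{prop:rp}
Suppose that $\Gamma$ has a zero of finite order $d$ at $0$, and let $M=2d+1$. For small $z=|z|e^{\im\theta}$ there are a real frequency $\omega=\lambda+O(|z|^2)$ and real functions $\bPhi[z]=(\Phi_1,\Phi_2)$ and $R[z]$, with $\bPhi$ of class $C^1$ in $z$, such that
\begin{equation}\label{eq:rp}
D\bPhi[z](\im\omega z)=\big(\Phi_2,\,-L\Phi_1-\sigma\Phi_1^3+R[z]\big)
\end{equation}
and the following hold.
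\begin{enumerate}
\item For $i,j\in\{0,1\}$, we have $\big|\partial_x^iD_z^j\big(\bPhi[z]-(\Re z,-\lambda\Im z)\phi\big)\big|\lesssim|z|^{3-j}e^{-3\gamma|x|}$.
\item $R[z]$ is supported in $[-1,1]$, and $|R[z]|\lesssim|z|^M$.
\item There are an odd $n\ge3$, a bounded real solution $g$ of $Lg=n^2\lambda^2g$, and a smooth periodic function $G$, such that $G(\theta)\cos n\theta$ has mean value $1$ and
\[
\langle R[z],g\rangle=|z|^MG(\theta)+O(|z|^{M+2}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Along \eqref{eq:IFT}, set $\Psi^+=\psi^+(\eps,\mu)$ and $\Psi^-=\tau\psi^-(\eps,\tau^2\mu)$. Let $\vartheta(x)$ be smooth, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. Put $\Psi=\vartheta\Psi^++(1-\vartheta)\Psi^-$ and
\[
\bPhi[z]=|z|\,(\Psi,\omega\partial_\theta\Psi)\big|_{\mu=\sigma|z|^2}.
\]
Claim 1 follows from Lemma \ref{lem:analytic} and Cauchy's estimates.

The difference $\Psi^+-\Psi^-$ solves a linear homogeneous equation. So its first nonzero Taylor coefficient $w$ in $\mu$ solves $\lambda^2\partial_\theta^2w+Lw=0$, and therefore has nonzero Cauchy data at $0$. It follows that $\Psi^+-\Psi^-=\mu^d(w+O(\mu))$ on $[-1,1]$ and that $w_1=0$. Hence \eqref{eq:rp} holds with
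\[
R[z]=|z|^M\big(\sigma^d[L,\vartheta]w+O(|z|^2)\big),
\]
supported in $[-1,1]$. Choose $n\ge3$ with $w_n\ne0$. All solutions of $Lg=n^2\lambda^2g$ are bounded, since $n\lambda>1$. For each of them $\langle[L,\vartheta]w_n,g\rangle$ equals the constant $w_ng'-w_n'g$, and we choose $g$ so that this constant is $2\sigma^d$.
\end{proof}

\section{Main estimates and proof of Theorems \ref{thm:main} and \ref{thm:FGR}}

We say that $\eps\in(0,1)$ is \emph{admissible} if there are $c_\pm>0$ such that $c_+\psi^+(\eps,8c_+^2)$ and $c_-\psi^-(\eps,8c_-^2)$ exist on $\R$ and coincide. Their common value is then a localized solution of \eqref{eq:per} with $\mu=8$. The three steps described in the introduction are the following.

\begin{proposition}[Global branch]\label{prop:branch}
If $\Gamma\equiv0$, then every sufficiently small $\eps>0$ is admissible.
\end{proposition}

\begin{proposition}[Passage through the threshold]\label{prop:cont}
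If every sufficiently small $\eps>0$ is admissible, then \eqref{eq:rec} has a solution for every negative value of $\eps^2$ sufficiently close to $0$.
\end{proposition}

\begin{proposition}[Arithmetic obstruction]\label{prop:arith}
If $p\equiv1\pmod6$ is prime and $\eps^2=-\frac2{p(p-3)}$, then \eqref{eq:rec} has no solution.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:FGR}]
There are infinitely many primes $p\equiv1\pmod6$. So Propositions \ref{prop:branch}--\ref{prop:arith} exclude $\Gamma\equiv0$.
\end{proof}

Theorem \ref{thm:FGR} makes Proposition \ref{prop:rp} available. Let $P_c$ be the orthogonal projection onto $\phi^\perp$, and let $\|f\|_{L^2_{-\gamma}}=\|e^{-\gamma|x|}f\|_{L^2}$.

\begin{lemma}[Modulation]\label{lem:mod}
For small $\delta$ we have $\mathbf u=\bPhi[z]+\bfeta$, with $z\in C^1$, $P_c\bfeta=\bfeta$ and $|z|+\|\bfeta\|_{\mathcal H}\lesssim\delta$. Moreover,
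\begin{gather}
\dot\eta_1=\eta_2+r_1,\qquad\dot\eta_2=-L\eta_1-\sigma\eta_1^3-P_cR[z]+r_2,\label{eq:eta}\\
|\dot z-\im\omega z|\lesssim\delta^2\|\eta_1\|_{L^2_{-\gamma}}+|z|^M,\label{eq:z}\\
\|e^{2\gamma|x|}(r_1,r_2)\|_{\mathcal H}\lesssim\delta^2\big(\|\eta_1\|_{L^2_{-\gamma}}+|z|^M\big).\label{eq:r}
\end{gather}
\end{lemma}

\begin{proof}
The map $z\mapsto(1-P_c)\bPhi[z]$ is a $C^1$ diffeomorphism near $0$ between real planes, and this defines $z$. By \eqref{eq:rp},
\[
\dot{\bfeta}+D\bPhi[z](\dot z-\im\omega z)=\big(\eta_2,\,-L\eta_1-\sigma(\eta_1^3+3\Phi_1\eta_1^2+3\Phi_1^2\eta_1)-R[z]\big).
\]
Applying $1-P_c$ gives \eqref{eq:z}. Applying $P_c$ gives \eqref{eq:eta} and \eqref{eq:r}, because $P_cD\bPhi[z]=O(|z|^2e^{-3\gamma|x|})$, and likewise for its $x$--derivative.
\end{proof}

Let $A$ be large, and let $\delta$ be small depending on $A$. Implicit constants are independent of $A$, while $C_A$ may depend on it. Set $\zeta=e^{-|x|/A}$ and $w=\zeta\eta_1$. We have $|w(x)|\le|w(0)|+|x|^{1/2}\|w'\|_{L^2}$ and $|w(0)|\lesssim\|w'\|_{L^2}+\|\eta_1\|_{L^2_{-\gamma}}$. Therefore
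\begin{equation}\label{eq:hardy}
\|\zeta^2\eta_1'\|_{L^2}+A^{-1}\|\zeta^2\eta_1\|_{L^2}\lesssim\|w'\|_{L^2}+\|\eta_1\|_{L^2_{-\gamma}} .
\end{equation}
For a bounded time interval $I=[0,t_0]$ we put
\[
X=\|w'\|_{L^2(I,L^2)},\quad X_2=\|\zeta^2\eta_2\|_{L^2(I,L^2)},\quad Y=\|\eta_1\|_{L^2(I,L^2_{-\gamma})},\quad Z=\|z^M\|_{L^2(I)},
\]
and $\mathcal N=X+X_2+Y+Z<\infty$. The following estimates are uniform in $t_0$.

\begin{proposition}[FGR estimate]\label{prop:FGR}
$Z\lesssim A^{-1/2}(X+Y)+C_A\delta(1+\mathcal N)$.
\end{proposition}

\begin{proposition}[Virial estimate]\label{prop:virial}
$X\lesssim Y+Z+C_A\delta(1+\mathcal N)$, and $X_2\le C_A(\delta+X+Y+Z)$.
\end{proposition}

\begin{proposition}[Smoothing estimate]\label{prop:smooth}
$Y\lesssim Z+A^{-1/2}(X+Y)+C_A\delta(1+\mathcal N)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Together, the three propositions give
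\[
X+Y+Z\lesssim A^{-1/2}(X+Y)+C_A\delta(1+\mathcal N).
\]
We fix $A$ large and obtain $\mathcal N\le C_A\delta(1+\mathcal N)$. So $\mathcal N\le 2C_A\delta$ for small $\delta$. Letting $t_0\to\infty$, reversing time and using \eqref{eq:hardy}, we get \eqref{eq:main1}.

Let $e(t)=\int\zeta^4(u_t^2+u_x^2+u^2)\,dx$. By \eqref{NLKG} the derivative of $e$ is bounded, and the bound on $\mathcal N$ gives $e^M\in L^1(\R)$. Hence $e(t)\to0$. Since $|z|^2\lesssim e$, this proves \eqref{eq:main2}.
\end{proof}

\section{Technical lemmas: tails near the threshold}\label{sec:tails}

In Sects.~\ref{sec:tails}--\ref{sec:cont} we take $\mu=8$. Here we solve, for complex $x$ and small $\eps$, the free equation
\begin{equation}\label{eq:free}
U''+K^2U=8U^3 .
\end{equation}
Its truncation to the first harmonic is $\alpha''=\eps^2\alpha+6\alpha^3$, which has the solution
\[
\alpha_\eps(y)=\frac{\eps}{\sqrt3\,\sinh\eps y},\qquad\alpha_0(y)=\frac1{\sqrt3\,y}.
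\]
We use the closed sectors
\begin{gather*}
\Sigma_0=\{|\arg x|\le\pi/4\},\qquad\Sigma_1=\{\pi/8\le\arg x\le\pi/4\},\\
Q_r=\{|\eps|\le r,\ \Re\eps\ge0,\ \Im\eps\le0\}.
\end{gather*}
A solution on a sector is meant to be continuous with values in $\HH^1$, and holomorphic in the interior. For $n\ge3$ we take $\Re k_n>0$. Then, for small $r$ and $\eps\in Q_r$,
\begin{equation}\label{eq:kn}
\Im k_n\ge0,\qquad|e^{\im k_nx}|\le e^{-n|x|/3}\quad\text{for }x\in\Sigma_1 .
\end{equation}

We call a bounded map of $\eps\in Q_r$ and of other complex variables \emph{regular} if it has three properties: it is holomorphic in the other variables; it is continuous in $\eps$, uniformly with respect to them; and it is holomorphic in all the variables when $\eps$ is in the interior of $Q_r$.

\begin{lemma}[Standing tails]\label{lem:standing}
There are $\rho,r_0>0$ and, for $\eps\in[0,r_0]$, solutions $T_\eps(y)$ of \eqref{eq:free} on $\rho+\Sigma_0$, real for real $y$ and continuous in $\eps$, such that
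\begin{equation}\label{eq:Tbound}
|(T_\eps)_1(y)-\alpha_\eps(y)|\lesssim|y|^{-11/4}|e^{-\eps y}|,\qquad\|(T_\eps)_\perp(y)\|_1\lesssim|y|^{-3}|e^{-\eps y}| .
\end{equation}
For $\eps>0$ and large $\Re y$,
\begin{equation}\label{eq:Tseries}
T_\eps=c\,\psi(\eps,8c^2),\qquad c=2\eps/\sqrt3 .
\end{equation}
\end{lemma}

\begin{lemma}[Outgoing tails]\label{lem:outgoing}
For every sufficiently large real $\xi_0$ there are $r>0$ and solutions $\cU=\cU(\eps,\xi,h)$ of \eqref{eq:free} on $\Sigma_1$, defined for
\[
\eps\in Q_r,\qquad|\xi-\xi_0|<1,\qquad h\in\HH^1_\perp,\quad\|h\|_1<\xi_0^{-23/8},
\]
with the following properties.
\begin{enumerate}
\item $\|\cU(x)-\alpha_\eps(x+\xi)\cos\theta\|_1\lesssim(|x|+\xi_0)^{-9/4}|e^{-\eps x}|$.
\item $\cU_\perp(0)=h+\beta$ and $\cU_\perp'(0)=\im K(h-\beta)$, where $\beta=\beta(\eps,\xi,h)$ is bounded in $\HH^2$.
\item The maps $\cU(x)\in\HH^1$, $\beta\in\HH^1$ and $\cU_1'(0)\in\C$ are regular.
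\item For real $\eps$ we have $T_\eps(\cdot+\xi)=\cU(\eps,\xi,h_\eps(\xi))$, where $h_\eps(\xi)$ is continuous in $(\eps,\xi)$ and holomorphic in $\xi$.
\item For real $\xi$ and $e\in\HH^1_\perp$, let $v=v_\xi[e]:=D_h\cU(0,\xi,h_0(\xi))e$. Then, at $x=0$,
\begin{equation}\label{eq:flux}
\cW\big(T_0'(\cdot+\xi),v\big)=0,\qquad\Im(v',\bar v)\ge\|e\|_0^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemmas \ref{lem:standing} and \ref{lem:outgoing}]
For the first lemma we work on $\Sigma_0$, with $\eps\in[0,r]$, $\xi=\xi_0=\rho$ and $y=x+\rho$. For the second we work on $\Sigma_1$. In both cases $\xi_0$ is large and $r\xi_0$ is small. Set
\[
\alpha=\alpha_\eps(x+\xi),\qquad s=|x|+\xi_0,\qquad E=|e^{-\eps x}|\le e^{-|\eps x|/3}.
\]
The point $\eps(x+\xi)$ either has modulus at most $1$ or has argument in $[-7\pi/16,7\pi/16]$. Consequently
\begin{equation}\label{eq:alpha}
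|\alpha|\sim(s^{-1}+|\eps|)E,\qquad|\alpha'|\sim(s^{-1}+|\eps|)^2E,\qquad(1+|\eps|s)^3E\lesssim1 .
\end{equation}

\emph{The integral equations.} For $U=\alpha\cos\theta+v$, equation \eqref{eq:free} becomes
\begin{align*}
v_1''-(\eps^2+18\alpha^2)v_1&=F_1:=8(U^3)_1-6\alpha^3-18\alpha^2v_1,\\
v_\perp''+K^2v_\perp&=F_\perp:=8(U^3)_\perp .
\end{align*}
Since $\alpha'$ solves the first homogeneous equation, we impose
\begin{equation}\label{eq:v1}
v_1(x)=\int_x^\infty\mathcal G(x,y)F_1(y)\,dy,\qquad\mathcal G(x,y)=\alpha'(x)\alpha'(y)\int_x^y\frac{dy_1}{\alpha'(y_1)^2}.
\end{equation}
Unless a direction is indicated, integrals are taken along the ray from $0$ through $x$. For $v_\perp$ we impose, respectively on $\Sigma_0$ and on $\Sigma_1$,
\begin{align}
v_\perp(x)&=\frac1{2\im K}\sum_\pm\pm\int_x^{x+e^{\pm\im\pi/4}\infty}e^{\pm\im K(y-x)}F_\perp\,dy,\label{eq:vst}\\
v_\perp(x)&=e^{\im Kx}h+\frac1{2\im K}\Big(\int_0^xe^{\im K(x-y)}F_\perp\,dy+\int_x^\infty e^{\im K(y-x)}F_\perp\,dy\Big).\label{eq:vout}
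\end{align}

\emph{The contraction.} We work in the closed unit ball of the space of holomorphic functions on the sector with norm
\[
\|v\|_*=\sup_x E^{-1}\big(s^{9/4}|v_1|+s^{11/4}\|v_\perp\|_1\big).
\]
The terms of $F_1$ are of the types $\alpha^2v_\perp$, $\alpha v^2$ and $v^3$. So, by \eqref{eq:alpha}, on this ball
\[
|F_1|\lesssim E^2s^{-19/4},\qquad\|F_\perp\|_1\lesssim E^2s^{-3}.
\]
The corresponding Lipschitz constants with respect to $\|v\|_*$ are $O(E^2s^{-19/4})$ and $O(E^2s^{-17/4})$. Again by \eqref{eq:alpha}, $|\alpha'|$ is comparable to a decreasing function along each ray, so that
\[
|\mathcal G(x,y)|\lesssim|y-x|\,\frac{|\alpha'(x)|}{|\alpha'(y)|}\lesssim\frac{s(y)^3}{s(x)^2}\,\frac{E(x)}{E(y)} .
\]
Therefore the right hand side of \eqref{eq:v1} is $O(Es^{-11/4})$, and its derivative at $0$ is $O(\xi_0^{-15/4})$. By \eqref{eq:kn}, the integral terms in \eqref{eq:vst} and \eqref{eq:vout} are $O(Es^{-3})$ in $\HH^2$. Finally, $\|e^{\im Kx}h\|_*\lesssim\xi_0^{-1/8}$.

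These bounds allow us to deform the paths of integration, so the right hand sides are holomorphic in $x$. For large $\xi_0$ they define a contraction of the ball. Its fixed point gives \eqref{eq:Tbound} and Claim 1. It also gives Claim 2, with $\beta=(2\im K)^{-1}\int_0^\infty e^{\im Ky}F_\perp\,dy$. The system \eqref{eq:v1}, \eqref{eq:vst} is invariant under $v(x)\mapsto\overline{v(\bar x)}$, so $T_\eps$ is real on the real axis.

\emph{Dependence on the parameters.} With $e^{\eps x}v$ as unknown, the ball does not depend on $\eps$. The contraction map gains a negative power of $s$, so large $|x|$ contributes uniformly little to its norm. For bounded $|x|$ the map is continuous in $\eps$, uniformly on the ball. This follows from dominated convergence, since the kernels in \eqref{eq:vst} and \eqref{eq:vout} are Lipschitz in $\eps$ uniformly in $n$. On $\Sigma_1$ the map is also bounded and pointwise holomorphic in the parameters, hence regular. The fixed point inherits these properties. This gives the continuity of $T_\eps$ and Claim 3.

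\emph{Proof of \eqref{eq:Tseries}.} On the real axis, the difference $D$ of the two sides is $o(e^{-\eps y})$. It solves $D''+K^2D=F$ with $\|F\|_1\lesssim e^{-2\eps y}\|D\|_1$. Hence
\[
D(y)=\int_y^\infty K^{-1}\sin(K(y_1-y))F(y_1)\,dy_1,
\]
which forces $D=0$ for large real $y$, and then for large $\Re y$ by analyticity.

\emph{Claim 4.} By \eqref{eq:Tbound}, $v=T_\eps(\cdot+\xi)-\alpha\cos\theta$ lies in the unit ball on $\Sigma_1$. It satisfies \eqref{eq:v1}, after a deformation of the path. Subtract from $v_\perp$ the integral terms of \eqref{eq:vout}. What remains is a solution of the homogeneous equation which is bounded on $\Sigma_1$. So it equals $e^{\im Kx}h$, with $\|h\|_1\lesssim\xi_0^{-3}$. Uniqueness of the fixed point gives the claim.

\emph{Claim 5.} Both $T_0'(\cdot+\xi)$ and $v_\xi[e]$ solve the linearized equation and decay in $\Sigma_1$. So their Wronskian, being constant, is zero.

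Next, differentiate \eqref{eq:v1} and \eqref{eq:vout} in $h$. The Lipschitz estimates above remain true for the resulting linear system when $\|\cdot\|_1$ is replaced by $\|\cdot\|_0$ in the definition of $\|\cdot\|_*$. In this weaker norm, $v=v_\xi[e]$ is $O(\xi_0^{11/4}\|e\|_0)$. With $\dot\beta=D_h\beta\,e$, we deduce
\[
|v_1(0)|\lesssim\|e\|_0,\qquad|v_1'(0)|\lesssim\xi_0^{-1}\|e\|_0,\qquad\|K\dot\beta\|_0\lesssim\xi_0^{-3/2}\|e\|_0 .
\]
By Claim 2, at $x=0$,
\[
\Im(v',\bar v)=\sum_{n\ge3}k_n\big(|e_n|^2-|\dot\beta_n|^2\big)+\Im(v_1'\bar v_1)\ge(\sqrt8-C\xi_0^{-1})\|e\|_0^2 .\qedhere
\]
\end{proof}

For $r_0<\eps\le1$ we define $T_\eps$ by \eqref{eq:Tseries}. After increasing $\rho$, the map $\CD T_\eps(y)$ is continuous on $[0,1]\times[\rho,\infty)$ and analytic in $y$. By \eqref{eq:Tbound}, Cauchy's estimates and \eqref{eq:series},
\begin{equation}\label{eq:Tasym}
\CD T_\eps(y)=\alpha_\eps(y)\big[(1,-\eps)\cos\theta+o(1)\big]\quad\text{as }y\to+\infty,
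\end{equation}
uniformly in $\eps\in[0,1]$. By uniqueness for the Cauchy problem in $x$, neither $\CD T_\eps(y)$ nor $\CD T_\eps'(y)$ ever vanishes.

\section{Proof of Proposition \ref{prop:branch}}

For $\eps\in[0,1)$, let $\cZ_\eps$ be the set of the $(x_+,x_-)\in\R^2$ for which \eqref{eq:per}, with $\mu=8$, has a real solution $U$ on $\R$ such that
\[
U(x)=T_\eps(\pm x-x_\pm)\qquad\text{for }\pm x\ge\max(\ell_0,\rho+x_\pm).
\]
Let $\cZ=\{(\eps,x_+,x_-):0\le\eps<1,\ (x_+,x_-)\in\cZ_\eps\}$. For $\eps>0$ we put $c_\pm=(2\eps/\sqrt3)e^{\eps x_\pm}$. By \eqref{eq:Tseries}, $\eps$ is admissible exactly when $\cZ_\eps\ne\emptyset$.

\begin{lemma}\label{lem:apriori}
The coordinates $x_\pm$ are bounded above on $\cZ$. For any $\ell$ and any $\eps_1<1$, the quantity $\sup_{|x|\le\ell}\|\CD U(x)\|_{\mathcal E}$ is bounded on $\cZ\cap\{\eps\le\eps_1\}$.
\end{lemma}

\begin{proof}
Set $q=\|U\|_0^2$ and $H=\|U'\|_0^2+\omega^2\|U\|_1^2-q-4(U^3,U)$. Equation \eqref{eq:per} gives
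\begin{equation}\label{eq:convex}
H'=Vq',\qquad q''=4\|U'\|_0^2+8(U^3,U)+2Vq-2H .
\end{equation}
The functions $H,q,q'$ tend to $0$ at $\pm\infty$, and $q^2\le2(U^3,U)$. For $|x|>\ell_0$ we thus have $H=0$ and $q''\ge4q^2$. Integrating from infinity, we find $q\lesssim(|x|-\ell_0)^{-2}$ there. Since $\inf_\eps\|T_\eps(\rho)\|_0>0$, the $x_\pm$ are bounded above.

Now integrate the second identity in \eqref{eq:convex}, using $\int H=-\int xVq'$. This gives
\[
\int_\R\big(\|U'\|_0^2+q^2\big)\,dx\lesssim\int_{-\ell_0}^{\ell_0}\big(q+q^{1/2}\|U'\|_0\big)\,dx .
\]
So the left hand side is bounded on $\cZ$, and then so is $\sup|H|$. For $\eps\le\eps_1$ it follows that $U$ is bounded in $H^1$, hence in $L^6$, of $[0,2\pi]\times[-\ell,\ell]$. We may assume that $\ell$ is large, so that $\CD U(\ell)$ is bounded. The linear energy estimate in $x$, with source $8U^3$, completes the proof.
\end{proof}

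From now on $\ell>\max(\ell_0,\rho+\sup_{\cZ}x_\pm)$ and $J=[-\ell,\ell]$.

\begin{lemma}\label{lem:compact}
Every sequence in $\cZ$ has a subsequence for which one of the following holds.
\begin{enumerate}
\item It converges in $\cZ$, and the corresponding solutions converge in $C(J,\HH^1)$.
\item $\eps\to\kappa$, $c_+\to0$ and $c_-/c_+\to\tau_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index of the sequence. We may assume that $\eps\to\eps_\infty\in[0,1]$ and that $x_\pm$ converge in $[-\infty,\infty)$.

Suppose first that $\eps_\infty<1$. If both limits of $x_\pm$ are finite, the Cauchy data at $\pm\ell$ converge. Continuous dependence and Lemma \ref{lem:apriori} then give the first alternative.

Otherwise, say $x_+\to-\infty$; the other case is symmetric. By \eqref{eq:Tasym} and the small data theory in $x$, the function $U/\alpha_\eps(\ell-x_+)$ converges on $J$, with its Cauchy data, to $y(x)\cos\theta$, where
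\[
Ly=(1-\eps_\infty^2)y,\qquad y(\ell)=1,\qquad y'(\ell)=-\eps_\infty .
\]
In particular $\CD U(-\ell)\to0$, so $x_-\to-\infty$. Using \eqref{eq:Tasym} at $-\ell$, we get
\[
y'(-\ell)=\eps_\infty y(-\ell),\qquad\frac{\alpha_\eps(\ell-x_-)}{\alpha_\eps(\ell-x_+)}\to y(-\ell).
\]
Thus $y$ is an eigenfunction if $\eps_\infty>0$, and a threshold resonance if $\eps_\infty=0$. By Assumptions \ref{ass:mode} and \ref{ass:res}, $\eps_\infty=\kappa$ and $y(-\ell)=\tau_0$. This is the second alternative.

It remains to exclude $\eps_\infty=1$, that is, $\omega\to0$. For each fixed $\theta$, the function $\psi(1,\mu)$ solves $\psi''=\psi+\mu\psi^3$. It vanishes at $\theta=\pi/2$, and therefore $\partial_\theta\psi(1,\mu)=-e^{-x}$ there. Now $u(t,x)=U(\pi/2+\omega t,x)$ solves $\partial_t^2u+Lu+8u^3=0$. Since the $c_\pm$ are bounded, we have, in $C^1_{\rm loc}(\R_t)$,
\[
\frac{(u,u')(t,\pm\ell)}{c_\pm\,\omega}\to-te^{-\ell}(1,\mp1).
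\]
Solve in $x$ starting from $\ell$, using finite speed of propagation and the small data theory. We find that $u/(c_+\omega)$ converges on $J$, with its Cauchy data and locally in $t$, to $-ty(x)$. Here $Ly=0$ and $y=e^{-x}$ near $\ell$. Comparing the two limits at $-\ell$ gives $y'(-\ell)=y(-\ell)$. So $0$ is an eigenvalue of $L$, contrary to Assumption \ref{ass:mode}.
\end{proof}

\begin{lemma}\label{lem:discrete}
For every $\eps\in[0,1)$ the set $\cZ_\eps$ is discrete, and $\cZ_0$ is finite.
\end{lemma}

\begin{proof}
Near one of its points, $\cZ_\eps$ is defined by an equation
\begin{equation}\label{eq:AB}
\mathbf A(x_+)=\mathbf B(x_-).
\end{equation}
Here $\mathbf A(x_+)$ is the Cauchy data at $-\ell$ of the solution with data $\CD T_\eps(\ell-x_+)$ at $\ell$, and $\mathbf B(x_-)=(T_\eps,-T_\eps')(\ell-x_-)$. Both maps are real and analytic, and $\mathbf B'\ne0$. One scalar component of \eqref{eq:AB} thus determines $x_-$ as an analytic function of $x_+$. So either the point is isolated, or $\cZ_\eps$ contains an analytic graph over a whole neighborhood of $x_+$.

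The set of the coordinates $x_+$ of the nonisolated points is therefore open in $\R$. It is closed by Lemma \ref{lem:compact} and bounded above by Lemma \ref{lem:apriori}. Hence it is empty. Finally, $\cZ_0$ is compact by Lemma \ref{lem:compact}, so it is finite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:branch}]
By Lemmas \ref{lem:analytic} and \ref{lem:compact}, $\cZ'=\cZ\cap\{\eps>0\}$ is a closed real analytic subset of $(0,1)\times\R^2$. By Lemma \ref{lem:discrete} its dimension is at most one. Such a set is a locally finite graph in which an even number of half--edges leaves each point, see Sullivan \cite{Su}.

If $\Gamma\equiv0$, then for small $c>0$ the set $\cZ'$ contains the arc
\[
\eps=\eps(8c^2),\qquad c_+=c,\qquad c_-=c\,\tau(8c^2).
\]
By \eqref{eq:IFT}, every point of $\cZ'$ with $(\eps,c_-/c_+,c_+)$ close to $(\kappa,\tau_0,0)$ lies on this arc. Let $\mathcal C$ be the connected component of $\cZ'$ which contains the arc. For a small $c_1$, remove from $\mathcal C$ the part $0<c<c_1$ of the arc.

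If $\inf_{\mathcal C}\eps>0$, what remains is compact, by Lemma \ref{lem:compact}. It is then a finite graph with exactly one vertex of odd degree, namely the point $c=c_1$. This is impossible. So $\inf_{\mathcal C}\eps=0$, and the proposition follows because $\mathcal C$ is connected.
\end{proof}

\section{Proof of Proposition \ref{prop:cont}}\label{sec:cont}

Take $\ell$ so large that Lemma \ref{lem:outgoing} applies with $\xi_0=\ell-x_\pm$ for all the points of $\cZ_0$. For the moment, fix one such point $(x_+^0,x_-^0)$. We look for a solution $W$ of \eqref{eq:per} on $J$ which joins two outgoing tails $\cU^\pm=\cU(\eps,\xi_\pm,h_\pm)$:
\begin{equation}\label{eq:match}
(W,\pm W')(\pm\ell)=\CD\cU^\pm(0).
\end{equation}
The unknown is
\[
\mathsf P=(W,h_+,h_-,\xi_+,\xi_-)\in C(J,\HH^1)\times(\HH^1_\perp)^2\times\C^2 .
\]
Set $N=VW+8W^3$ and $\beta^\pm=\beta(\eps,\xi_\pm,h_\pm)$. By Claim 2 of Lemma \ref{lem:outgoing}, the problem is equivalent to
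\begin{align*}
W_\perp(x)&=e^{\im K(\ell-x)}\beta^++e^{\im K(\ell+x)}\beta^-+\frac1{2\im K}\int_Je^{\im K|x-y|}N_\perp(y)\,dy,\\
h_\pm&=W_\perp(\pm\ell)-\beta^\pm,\\
W_1(x)&=\cU_1^+(0)+(x-\ell)(\cU_1^+)'(0)+\int_x^\ell(y-x)(\eps^2W_1+N_1)(y)\,dy,
\end{align*}
together with two scalar conditions. These say that the last right hand side has value $\cU_1^-(0)$ and derivative $-(\cU_1^-)'(0)$ at $x=-\ell$. We write the whole system as $\mathcal F(\eps,\mathsf P)=0$.

The map $\mathcal F$ is regular. Indeed, by \eqref{eq:kn}, the operators $e^{\im Kx}$ with $0\le x\le2\ell$ are contractions, and as operators $\HH^2_\perp\to\HH^1_\perp$ they are Lipschitz in $(\eps,x)$.

By Claim 4 of Lemma \ref{lem:outgoing}, the chosen point of $\cZ_0$ gives a solution $(0,\mathsf P_0)$. The derivative $D_{\mathsf P}\mathcal F(0,\mathsf P_0)$ is Fredholm of index $0$. This is because the integral terms and the terms containing $\beta^\pm$ are compact, by the Arzel\`a--Ascoli theorem, while the rest is, up to finite rank, triangular with the identity on the diagonal.

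\begin{lemma}\label{lem:LS}
Near $(0,\mathsf P_0)$, and with $s=\xi_+-(\ell-x_+^0)$, the equation $\mathcal F=0$ is equivalent to
\[
\mathsf P=\mathsf P(\eps,s),\qquad f(\eps,s)=0,
\]
where $\mathsf P(\eps,s)$ and the scalar function $f$ are regular. Moreover, $f(0,\cdot)\not\equiv0$.
\end{lemma}

\begin{proof}
Let $\dot{\mathsf P}$ be in the kernel of $D_{\mathsf P}\mathcal F(0,\mathsf P_0)$, and set $e_\pm=\dot h_\pm-\partial_\xi h_0(\xi_\pm)\dot\xi_\pm$. Then $\dot W$ solves a linear equation with real coefficients, so $\Im(\dot W',\overline{\dot W})$ is constant on $J$. Its boundary values are
\[
(\dot W,\pm\dot W')(\pm\ell)=\dot\xi_\pm\CD T_0'(\xi_\pm)+\CD v_{\xi_\pm}[e_\pm](0).
\]
By \eqref{eq:flux}, and since $T_0'$ is real, the constant is at least $\|e_+\|_0^2$ and at most $-\|e_-\|_0^2$. Hence $e_\pm=0$. If in addition $\dot\xi_+=0$, then $\dot W=0$ by uniqueness for the Cauchy problem, and so $\dot{\mathsf P}=0$.

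The restriction of $D_{\mathsf P}\mathcal F(0,\mathsf P_0)$ to $\{\dot\xi_+=0\}$ is therefore injective, with range of codimension one. The Lyapunov--Schmidt reduction gives the first assertion.

Suppose now that $f(0,\cdot)\equiv0$, so that $\mathsf P(0,s)$ is a holomorphic curve of solutions. Along it, set $e_\pm(s)=h_\pm-h_0(\xi_\pm)$.

If $e_+\equiv e_-\equiv0$, then \eqref{eq:AB} holds along the curve, with $x_\pm=\ell-\xi_\pm$. The map $\mathbf B$ is real and is injective in a complex neighborhood of $x^0_-$. So $x_-$ is real for real $s$, and this contradicts Lemma \ref{lem:discrete}.

Otherwise, $e_\pm=s^ke^0_\pm+O(s^{k+1})$, with $k\ge1$ and $(e^0_+,e^0_-)\ne0$. Let $s>0$ be small, and set $B=\Im W$ and $\dot W=\partial_sW$. As $\xi_+$ is real, $\CD B(\ell)=O(s^k)$. Since
\[
B''=\partial_\theta^2B+(1+V)B+8\big(3(\Re W)^2-B^2\big)B,
\]
we have $\CD B=O(s^k)$ on all of $J$. At $-\ell$ this yields $\Im\xi_-=O(s^k)$, because $\CD T_0'\ne0$. Furthermore,
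\begin{equation}\label{eq:wr}
\frac d{dx}\cW(\dot W,B)=8\Big(\big(3W^2-3(\Re W)^2+B^2\big)\dot W,B\Big)=O(s^{2k}).
\end{equation}
On the other hand, expand \eqref{eq:match} around the real point $\Re\xi_\pm$. With $T_0'$ and $v$ taken at that point,
\begin{align*}
(B,\pm B')(\pm\ell)&=(\Im\xi_\pm)\,\CD T_0'+\Im\CD v[e_\pm]+O(s^{2k}),\\
(\dot W,\pm\dot W')(\pm\ell)&=(\partial_s\xi_\pm)\,\CD T_0'+\CD v[\partial_se_\pm]+O(s^k).
\end{align*}
In the Wronskian of the main terms, all the contributions containing $T_0'$ vanish by \eqref{eq:flux}. Also $\cW(v,\Im v)=-\Im(v',\bar v)$. Using \eqref{eq:flux} once more, we get
\[
\Re\big[\cW(\dot W,B)(\ell)-\cW(\dot W,B)(-\ell)\big]\le-ks^{2k-1}\big(\|e^0_+\|_0^2+\|e^0_-\|_0^2\big)+O(s^{2k}).
\]
For small $s$ this contradicts \eqref{eq:wr}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
For each of the finitely many points of $\cZ_0$, choose a small $s_0>0$ such that $f(0,s)\ne0$ on $|s|=s_0$. By Rouch\'e's theorem, for small $r$ the number of zeros of $f(\eps,\cdot)$ in $|s|<s_0$ is independent of $\eps\in Q_r$. Collecting the zeros for all the points of $\cZ_0$, with multiplicity, we get an unordered list of solutions $\mathsf P^1(\eps),\dots,\mathsf P^\nu(\eps)$.

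By hypothesis, $\cZ_\eps\ne\emptyset$ for small $\eps>0$. By Lemma \ref{lem:compact} and Claim 4 of Lemma \ref{lem:outgoing}, we can decrease $r$ so that the following holds:
\begin{equation}\label{eq:oneof}
\text{for each real $\eps\in(0,r]$, some $\mathsf P^i(\eps)$ has }\cU^+=T_\eps(\cdot+\xi_+).
\end{equation}

Fix $k\in(0,r)$, and let $Q'=\{\eps\in Q_r:|\eps|\ge k/2\}$. Let $\Sigma'$ be the set of the points of $\Sigma_1$ at distance greater than $2\pi/k$ from $\partial\Sigma_1$; it is a translate of the interior of $\Sigma_1$. Let $\mathcal D$ be the vector space of the finite linear combinations of the functions
\[
(\eps,\mathsf P)\longmapsto\cU_n^+(x+\im\pi/\eps)+\cU_n^+(x),\qquad x\in\Sigma',\quad n\text{ odd},
\]
where $\eps\in Q'$. For $D\in\mathcal D$ set
\[
\Pi_D(\eps)=\prod_{i=1}^\nu D(\eps,\mathsf P^i(\eps)).
\]
This product is a polynomial in the power sums of its factors. The power sums are sums of integrals
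\[
\frac1{2\pi\im}\oint_{|s|=s_0}D(\eps,\mathsf P(\eps,s))^j\,\frac{\partial_sf(\eps,s)}{f(\eps,s)}\,ds .
\]
So $\Pi_D$ is continuous on $Q'$ and holomorphic in its interior.

For real $\eps>0$, formula \eqref{eq:Tseries} shows that $T_\eps$ is a series in odd powers of $e^{-\eps y}$. Hence $T_\eps(y+\im\pi/\eps)=-T_\eps(y)$. By \eqref{eq:oneof}, $\Pi_D$ vanishes on the boundary segment $[k/2,r]$. By the Schwarz reflection principle it vanishes on all of $Q'$.

Take now $\eps=-\im k$. Each $D\in\mathcal D$ vanishes at one of the $\mathsf P^i(-\im k)$. A complex vector space is not a finite union of proper subspaces, so there is one index $i$ at which all the $D\in\mathcal D$ vanish. The corresponding tail satisfies
\[
\cU^+(x-\pi/k)=-\cU^+(x)\qquad\text{for }x\in\Sigma' .
\]
It therefore extends from $\Sigma'$ to an antiperiodic holomorphic solution of \eqref{eq:free} in a half plane $\Im x>C$. By Claim 1 of Lemma \ref{lem:outgoing}, its Fourier expansion is
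\[
\cU^+=\sum_{j\ge1\text{ odd}}U^{(j)}(\theta)e^{-j\eps x},\qquad U^{(1)}=c\cos\theta,\quad c=\frac{2\eps}{\sqrt3}e^{-\eps\xi_+}\ne0 .
\]
Equation \eqref{eq:free} gives
\[
\big(n^2-1+(n^2-j^2)k^2\big)U_n^{(j)}=8\sum_{j_1+j_2+j_3=j}\big(U^{(j_1)}U^{(j_2)}U^{(j_3)}\big)_n .
\]
The factor on the left is positive for $n>j$. By induction, $U^{(j)}$ is a trigonometric polynomial of degree at most $j$. Thus $\cU^+$ is a power series in $\frac c2e^{\pm\im\theta-\eps x}$, and its coefficients solve \eqref{eq:rec} with $\eps^2=-k^2$.
\end{proof}

\section{Proof of Proposition \ref{prop:arith}}

Suppose that \eqref{eq:rec} has a solution. Here
\[
\Delta_{ab}=(a-b)^2-1-\frac{8ab}{p(p-3)},\qquad\text{so that}\quad\Delta_{p,p-3}=0 .
\]
We consider only indices with $a\le p$ and $b\le p-3$, and we set $j_*=(p-3)/2$. Congruences are taken modulo $p$ in the ring $\mathbb Z_{(p)}$ of the rationals with denominator prime to $p$. Apart from $(p,p-3)$, the indices are of three kinds.
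\begin{enumerate}
\item $ab=0$. Then $c_{ab}=1$, because $g=w/(1-w^2)$ solves $(w\partial_w)^2g-g=8g^3$.
\item $1\le a<p$ and $b\ge1$. Then $p$ does not divide $ab$, so $\Delta_{ab}^{-1}\in p\,\mathbb Z_{(p)}$.
\item $(a,b)=(p,2j)$ with $1\le j<j_*$. Then
\[
\Delta_{p,2j}\equiv4j^2-1+\tfrac{16}3j=4\big(j+\tfrac32\big)\big(j-\tfrac16\big).
\]
This is a unit. Indeed $0<2j+3<p$. Also $6j-1$ is odd and lies in $(0,3p)$, and it differs from $p$ since $p\equiv1\pmod6$.
\end{enumerate}
By induction on $a+b$, all these $c_{ab}$ belong to $\mathbb Z_{(p)}$, and those of the second kind are $\equiv0$.

Let $y_j=c_{p,2j}$, so that $y_0=1$, and set $S_j=\sum_{0\le i<j}(j-i)y_i$. Consider the sum in \eqref{eq:rec} for the index $(p,2j)$, with $1\le j\le j_*$. Modulo $p$, only products of factors $c_{a0}$, $c_{0b}$ and $y_i$ survive.

Such a product must contain a factor with first index $p$. If it did not, the odd number $p$ would be the sum of the odd first indices of two or three factors $c_{a0}$. Two is impossible by parity, and three would force $j=0$. So the surviving products are $y_ic_{0b}c_{0b'}$, with $b,b'$ odd and $b+b'=2(j-i)$, and with $y_i$ in any of three positions. The sum is therefore $\equiv3S_j$, and \eqref{eq:rec} gives
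\begin{equation}\label{eq:modp}
\big(j+\tfrac32\big)\big(j-\tfrac16\big)y_j\equiv6S_j\quad(1\le j<j_*),\qquad S_{j_*}\equiv0 .
\end{equation}

We have $S_0=0$, $S_1=1$ and $S_{j+1}-2S_j+S_{j-1}=y_j$. The polynomial
\[
P_j=\big(j+\tfrac32\big)\big(j-\tfrac16\big)\big(j+\tfrac23\big)
\]
satisfies $P_{j+1}-2P_j+P_{j-1}=6(j+\frac23)$. Let $C_j=P_jS_{j+1}-P_{j+1}S_j$. By \eqref{eq:modp},
\[
C_j-C_{j-1}=P_jy_j-6\big(j+\tfrac23\big)S_j\equiv0\qquad\text{for }1\le j<j_* .
\]
Hence $C_{j_*-1}\equiv C_0=P_0=-\frac16\not\equiv0$. But $S_{j_*}\equiv0$ by \eqref{eq:modp}, and $P_{j_*}\equiv0$ because $j_*+\frac32=\frac p2$. So $C_{j_*-1}\equiv0$, a contradiction. \qed

\section{Proof of Proposition \ref{prop:FGR}: the Fermi Golden Rule}

Fix $\chi\in C_c^\infty(\R)$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and let $\chi_A=\chi(\cdot/A)$. By \eqref{eq:hardy},
\begin{equation}\label{eq:comm}
\|[L,\chi_A]\eta_1\|_{L^2}\lesssim A^{-1}\big(\|w'\|_{L^2}+\|\eta_1\|_{L^2_{-\gamma}}\big).
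\end{equation}
Take $n$, $g$ and $G$ from Proposition \ref{prop:rp}, and let $\widetilde G$ be a periodic primitive of $G(\theta)\cos n\theta-1$. For $z=|z|e^{\im\theta}$ set
\[
\mathcal J=|z|^M\big(\langle\eta_2,\chi_Ag\rangle\cos n\theta+n\lambda\langle\eta_1,\chi_Ag\rangle\sin n\theta\big)+\lambda^{-1}|z|^{2M}\widetilde G(\theta).
\]
Then $|\mathcal J|\le C_A\delta^2$.

The functions $|z|^Me^{\im n\theta}$ and $|z|^{2M}\widetilde G(\theta)$ are $C^1$ in $z$, with gradients $O(|z|^{M-1})$ and $O(|z|^{2M-1})$. By \eqref{eq:z},
\[
\dot z=\im\lambda z+O\big(\delta^2|z|+\delta^2\|\eta_1\|_{L^2_{-\gamma}}\big).
\]
So, in computing $\dot{\mathcal J}$, we may replace $\dot z$ by $\im\lambda z$, with an error whose $L^1(I)$ norm is at most $C_A\delta^2\mathcal N^2$. The terms $r_1$, $r_2$ and $\eta_1^3$ of \eqref{eq:eta} produce errors of the same size.

The terms containing $\langle\eta_2,\chi_Ag\rangle$ cancel. So do those containing $\langle\eta_1,\chi_Ag\rangle$, because $Lg=n^2\lambda^2g$. Up to the errors above, we are left with
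\[
\dot{\mathcal J}=|z|^M\cos n\theta\,\big(\langle[L,\chi_A]\eta_1,g\rangle-\langle P_cR,\chi_Ag\rangle\big)+|z|^{2M}\big(G(\theta)\cos n\theta-1\big).
\]
Since $\langle\phi,g\rangle=0$, Proposition \ref{prop:rp} gives
\[
\langle P_cR,\chi_Ag\rangle=|z|^M\big(G(\theta)+O(\delta^2+e^{-\gamma A})\big).
\]
The function $[L,\chi_A]\eta_1$ is supported in $|x|\le2A$, and $g$ is bounded. Integrating over $I$ and using \eqref{eq:comm}, we obtain
\[
Z^2\lesssim A^{-1/2}Z(X+Y)+C_A\delta^2(1+\mathcal N^2).
\]
This proves the proposition. \qed

\section{Proof of Proposition \ref{prop:virial}}

We follow \cite{KMM2}. Let $\varphi_A=\int_0^x\zeta^2$ and $S_A=\varphi_A\partial_x+\frac12\zeta^2$. The operator $S_A$ is antisymmetric, and
\[
\langle\eta_1'',S_A\eta_1\rangle=-\|w'\|_{L^2}^2+\int\frac{\zeta'}\zeta ww'\,dx=-\|w'\|_{L^2}^2+A^{-1}w(0)^2 .
\]
By \eqref{eq:eta} and the usual regularization,
\begin{align*}
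\frac d{dt}\langle\eta_2,S_A\eta_1\rangle={}&-\|w'\|_{L^2}^2+A^{-1}w(0)^2-\frac\sigma4\int\zeta^2\eta_1^4\,dx\\
&+\langle r_2-P_cR-V\eta_1,S_A\eta_1\rangle+\langle\eta_2,S_Ar_1\rangle .
\end{align*}
For the quartic term, integrate by parts on each half line and drop the boundary terms, which are negative:
\[
\int\zeta^2\eta_1^4=\int e^{2|x|/A}w^4\le2A\int e^{2|x|/A}|w^3w'|\le2A\|\eta_1\|_{L^\infty}\Big(\int\zeta^2\eta_1^4\Big)^{1/2}\|w'\|_{L^2}.
\]
So that term is $O(A^2\delta^2\|w'\|_{L^2}^2)$. Since $|\varphi_A|\le|x|$, we also have
\[
\|e^{-2\gamma|x|}S_A\eta_1\|_{L^2}\lesssim\|w'\|_{L^2}+\|\eta_1\|_{L^2_{-\gamma}} .
\]
Finally, $|\langle\eta_2,S_A\eta_1\rangle|\lesssim A\delta^2$. Integrating over $I$ and using \eqref{eq:r}, we get
\[
X^2\lesssim A\delta^2+(Y+Z)(X+Y)+\delta^2\mathcal N^2,
\]
which gives the first estimate.

For the second, we integrate over $I$ the identity
\[
\frac d{dt}\langle\eta_2,\zeta^4\eta_1\rangle=\|\zeta^2\eta_2\|_{L^2}^2+\langle\eta_2,\zeta^4r_1\rangle-\langle L\eta_1+\sigma\eta_1^3+P_cR-r_2,\zeta^4\eta_1\rangle .
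\]
By \eqref{eq:hardy} and \eqref{eq:r}, this yields $X_2^2\le C_A(\delta+X+Y+Z)^2$. \qed

\section{Proof of Proposition \ref{prop:smooth}}

We use the following form of Kato smoothing.

\begin{lemma}\label{lem:kato}
Let $F_1,F_2\in L^2(I\times\R)$ be compactly supported in $x$. Suppose that $\dot v_1=v_2+F_1$ and $\dot v_2=-Lv_1+F_2$, with zero data at $t=0$. Then
\[
\|P_cv_1\|_{L^2(I,L^2_{-\gamma})}\lesssim\|F_1\|_{L^1_xL^2_t}+\|F_2\|_{L^1_xL^2_t}.
\]
\end{lemma}

\begin{proof}
Let $\Im\omega>0$ and $\eps=\sqrt{1-\omega^2}$, with $\Re\eps>0$. We recall two standard facts, see \cite{DT}. First,
\[
|f_\pm(x,\eps)|\lesssim\big(1+\max(\mp x,0)\big)e^{\mp x\Re\eps}.
\]
Second, the modulus of the Wronskian of $f_+$ and $f_-$ is $\gtrsim1+|\eps|$ in $\Re\eps\ge0$, outside any neighborhood of $\kappa$. Assumption \ref{ass:res} is used here at $\eps=0$.

These facts bound the kernel of $(L-\omega^2)^{-1}P_c$ by
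\[
C\,\frac{1+|x|}{1+|\omega|},
\]
uniformly in $y$, for $\omega^2$ away from $\lambda^2$. At $\omega^2=\lambda^2$ this kernel has a removable singularity, and the bound extends there by the maximum principle.

Extend $F_1,F_2$ by zero outside $I$. The Fourier--Laplace transform in time gives
\[
P_c\widehat v_1=(L-\omega^2)^{-1}P_c\big(\widehat F_2-\im\omega\widehat F_1\big).
\]
We conclude by Minkowski's inequality and Plancherel's theorem, letting $\Im\omega\to0^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
We apply Lemma \ref{lem:kato} to $(v_1,v_2)=\min(t,1)\chi_A\bfeta$. For functions supported in $|x|\le2A$ we have $\|F\|_{L^1_xL^2_t}\lesssim A^{1/2}\|F\|_{L^2_{t,x}}$. By \eqref{eq:eta}, the source terms are estimated in $L^1_xL^2_t$ as follows.
\begin{itemize}
\item The time cutoff contributes $O(A^{1/2}\delta)$.
\item By \eqref{eq:comm}, $[L,\chi_A]\eta_1$ contributes $O(A^{-1/2}(X+Y))$.
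\item The term $\chi_AP_cR$ contributes $O(Z)$.
\item The terms $\chi_A\eta_1^3$, $\chi_Ar_1$ and $\chi_Ar_2$ contribute at most $C_A\delta^2\mathcal N$.
\end{itemize}
This bounds $P_c\chi_A\eta_1$ for $t\ge1$. The times $t\le1$ contribute $O(\delta)$ to $Y$.

Finally, $\eta_1=P_c\chi_A\eta_1+P_c(1-\chi_A)\eta_1$. The projection $P_c$ is bounded on $L^2_{-\gamma}$ and, by \eqref{eq:hardy},
\[
\|(1-\chi_A)\eta_1\|_{L^2_{-\gamma}}\le e^{-\gamma A/2}\|\zeta^2\eta_1\|_{L^2}\lesssim A^{-1/2}\big(\|w'\|_{L^2}+\|\eta_1\|_{L^2_{-\gamma}}\big).\qedhere
\]
\end{proof}

\end{document}
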